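\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsfonts,enumerate}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\db}{\bar\partial}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Nebenh\"ulle and holomorphic approximation]{On the Nebenh\"ulle of a Smoothly Bounded Pseudoconvex Domain and its Role in Holomorphic Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
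Let $\Omega$ be any smoothly bounded pseudoconvex domain in $\bbC^n$. We prove that the functions holomorphic near $\Ob$ are dense in the Bergman space if and only if they are dense in $A^\infty(\Omega)$, if and only if $\Ob$ has a Stein neighborhood basis, if and only if $\Omega$ has trivial Nebenh\"ulle. These conditions also characterize the holomorphic convexity of $\Ob$ and the continuity of the Bergman kernel under approximation from outside. In particular, a Stein neighborhood basis is necessary for the Mergelyan property.
\end{abstract}

\maketitle

\section{Introduction}

The Nebenh\"ulle of a bounded domain $\Omega\subset\bbC^n$, a notion going back to Behnke~\cite{Be}, is the interior of the intersection of all pseudoconvex domains containing $\Ob$. It is called trivial when it equals $\Omega$. The worm domain of Diederich and Forn{\ae}ss~\cite{DF} is smoothly bounded and pseudoconvex, yet it has three defects: its Nebenh\"ulle is nontrivial, its closure has no Stein neighborhood basis, and the algebra $\cO(\Ob)$ of functions holomorphic near its closure is not dense in the usual spaces of holomorphic functions. Krantz, Peloso and Stoppato~\cite{KPS} found the same three defects in their worm domains in $\bbC^3$. They showed that every element of the closure of $\cO(\Ob)$ in the Bergman space $A^2(\Omega)$ extends to a fixed larger domain. In both cases the proof uses explicit families of annuli.

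One would like to know how these defects are related on an arbitrary smoothly bounded pseudoconvex domain, where no annuli are available. The known general results give sufficient conditions for approximation. A Stein neighborhood basis implies density in $A^2(\Omega)$, see~\cite[\S1.4]{Ch} and~\cite{LS}. Approximation up to the boundary has been obtained from Stein neighborhoods of controlled thickness~\cite{Ci,Du} or from transverse holomorphic vector fields~\cite{FN}; see also~\cite{BF,Sa,SS} and the survey~\cite{FFW}. In the converse direction, uniform approximation implies that $\Ob$ is holomorphically convex, by~\cite{HS}. For general compact sets, however, holomorphic convexity is weaker than the existence of a Stein neighborhood basis~\cite{Bj}. Moreover, this argument says nothing about approximation in $L^2$.

We prove that the three defects always occur together. Our main result, Theorem~\ref{thm:main}, states that the following properties are equivalent for every smoothly bounded pseudoconvex domain in $\bbC^n$:
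\begin{itemize}
\item $\Ob$ has a Stein neighborhood basis;
\item $\Omega$ has trivial Nebenh\"ulle;
\item $\cO(\Ob)$ is dense in $A^\infty(\Omega)=\cO(\Omega)\cap C^\infty(\Ob)$;
\item $\cO(\Ob)$ is dense in $A^2(\Omega)$;
\item $\Ob$ is holomorphically convex;
\item the Bergman kernel is continuous under approximation of $\Omega$ from outside.
\end{itemize}
For background on the last property, see~\cite[Problem 1.4.5]{Ch}. If these properties fail, then $\Omega$ behaves like the domains of~\cite{KPS}: all functions in $\cO(\Ob)$ extend to a fixed open set outside $\Ob$, where they are controlled by their norms in $L^2(\Omega)$.

The main tool replaces the transverse holomorphic vector fields of Forn{\ae}ss and Nagel~\cite{FN}, which need not exist. We show that there is always a field of inward \emph{cones} that is swept out by local holomorphic vector fields. It is an analytic set-valued function in the spirit of Oka and S{\l}odkowski, and it suffices for pushing pseudoconvex sets and plurisubharmonic functions across the boundary.

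One point of comparison calls for care. The note~\cite{St} is often quoted as showing that a trivial Nebenh\"ulle does not force a Stein neighborhood basis. We have not been able to consult it and compare its definitions and boundary regularity with ours. The implication proved here concerns $C^\infty$ boundaries and the definition given above, and its proof is entirely contained in Sections~\ref{sec:construction} and~\ref{sec:hulls}.

The material is arranged as follows.

Section~\ref{sec:construction} builds the field of cones.

Section~\ref{sec:hulls} studies the smallest locally pseudoconvex neighborhoods of $\Ob$. It ends with the dichotomy of Theorem~\ref{thm:dichotomy}.

Section~\ref{sec:approximation} states the approximation result, Theorem~\ref{thm:approximation}, and derives Theorem~\ref{thm:main} and some consequences.

Section~\ref{sec:proof} proves Theorem~\ref{thm:approximation}.

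\section{Basic construction}\label{sec:construction}

Throughout, $\Omega\subset\bbC^n$, $n\geq2$, is a bounded pseudoconvex domain with $C^\infty$ boundary. After a dilation, $\Ob$ lies in the open unit ball. We write $B(p,r)$ for the open ball with center $p$ and radius $r$.

Let $\rho$ be the signed distance to $\partial\Omega$, negative in $\Omega$. It is smooth near $\partial\Omega$. We set $\Omega_t=\{\rho<t\}$, and $\delta=-\rho$ on $\Omega$. With subscripts denoting derivatives, the outer unit normal is $\bn=2(\rho_{\bar1},\ldots,\rho_{\bar n})$. The complex normal component of $v\in\bbC^n$ at $z$ is
\[\nu(z,v)=\langle v,\bn(z)\rangle=2\sum_j\rho_j(z)v_j\,,\qquad\text{so that}\qquad d\rho_z(v)=\Re\nu(z,v)\,.\]
The complex Hessian of a function $u$ is $H_u(X,Y)=\sum u_{j\bar k}X_j\overline{Y_k}$. A vector $Z\in\bbC^n$ also acts as the constant coefficient operator $\sum Z_j\partial/\partial z_j$.

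We call $Z$ \emph{null} at $p\in\partial\Omega$ if $\nu(p,Z)=0$ and $H_\rho(Z,Z)=0$ at $p$. The first lemma is a pointwise version of two known facts: the normal rotates by a harmonic angle along a complex curve in the boundary~\cite{BF}, and D'Angelo's form is closed on the null space~\cite{BS}.

\begin{lemma}\label{lem:null}
Let $Z$ be a unit null vector at $p\in\partial\Omega$. There exist $\alpha\in\bbC$ and $\beta\in\bbR$, bounded in terms of $\Omega$ only, with the following property. If $v$ is a $\bbC^n$-valued holomorphic map near $p$ and $g(z)=\nu(z,v(z))$ does not vanish at $p$, then
\[\overline Zg=\bar\alpha g\,,\qquad Z\overline Z\log g=\beta\qquad\text{at }p\,.\]
\end{lemma}

\begin{proof}
All quantities are evaluated at $p$. Since the Levi form is semidefinite, $H_\rho(X,Z)=0$ for every complex tangent vector $X$. Hence $\sum_k\rho_{j\bar k}\overline{Z_k}=\bar\alpha\rho_j$ for some $\alpha$, which gives the first identity. Differentiating once more,
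\[Z\overline Zg=\bar\alpha\,Zg+2Q\,,\qquad Q:=\sum\rho_{jl\bar k}v_jZ_l\overline{Z_k}-\bar\alpha\sum\rho_{jl}v_jZ_l\,.\]
Therefore $Z\overline Z\log g=2Q/g$.

Extend $Z$ to the complex tangent field $\widetilde Z(z)=Z-\nu(z,Z)\bn(z)$, and set $\ell=H_\rho(\widetilde Z,\widetilde Z)$. Then $\ell\geq0$ on $\partial\Omega$ and $\ell(p)=0$. So $d\ell=c\,d\rho$ at $p$, with $c$ real and bounded in terms of $\Omega$. Using $H_\rho(\bn,Z)=\bar\alpha/2$ and $2H_\rho(v,Z)=\bar\alpha g$, we obtain
\begin{align*}
\frac c2\,g=\sum_j v_j\ell_j&=\sum\rho_{jl\bar k}v_jZ_l\overline{Z_k}-2\Big(\sum\rho_{jl}v_jZ_l\Big)H_\rho(\bn,Z)-2H_\rho(v,Z)H_\rho(Z,\bn)\\
&=Q-\frac{|\alpha|^2}2\,g\,.
\end{align*}
The second identity follows, with $\beta=c+|\alpha|^2$.
\end{proof}

\begin{definition}\label{def:cones}
For parameters $t\geq4$ and $M,M'\geq0$, set
\[\theta=\tfrac14(1+|z|^2)+M\rho+M'\rho^2\,,\qquad K=t\exp\big(t|z|^2+M\rho+M'\rho^2\big)\,.\]
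We only consider points $z$ so close to $\partial\Omega$ that $\frac18<\theta<\frac\pi4$ and $K>2$. For such $z$ we define the closed convex cone
\[C(z)=\big\{v\in\bbC^n:\ |\Im\nu(z,v)|+\tan\theta(z)\Re\nu(z,v)\leq0\,,\ \ |v|+K(z)\Re\nu(z,v)\leq0\big\}\,.\]
\end{definition}

\begin{proposition}\label{prop:cones}
There are $t,M,M'$ and $r_0,C_1>0$ with the following property. If $|\rho(z_0)|<r_0$ and $v_0\in C(z_0)$, then there is a holomorphic map $v$, defined near $z_0$, such that
\[v(z_0)=v_0\,,\qquad\|v'(z_0)\|\leq C_1|v_0|\,,\qquad v(z)\in C(z)\ \text{ for all $z$ near }z_0\,.\]
\end{proposition}

\begin{proof}
For $v_0=0$ take $v\equiv0$. Otherwise we may assume $|v_0|=1$. Where $\Re\nu<0$, put
\[a(z,v)=\arg(-\nu(z,v))\in(-\tfrac\pi2,\tfrac\pi2)\,,\qquad b(z,v)=\log|v|-\log(-\Re\nu(z,v))\,.\]
Then $C(z)\setminus\{0\}$ is described by $|a|\leq\theta$ and $b\leq\log K$. If both inequalities are strict at $(z_0,v_0)$, we take $v$ constant. Let $S_1$ be the set of pairs $(z_0,v_0)$ under consideration with $|a|=\theta$, and $S_2$ the set of those with $b=\log K$.

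\emph{Choice of $v$.} Let $\nu_0=\nu(z_0,v_0)$ and $s=a(z_0,v_0)/\theta(z_0)\in[-1,1]$. We look for
\[v(z)=(1+\lambda(z))\,v_0+\mu(z)\,\bn(z_0)\,,\]
where $\lambda,\mu$ are holomorphic polynomials of degree at most two vanishing at $z_0$. Set
\[F(z)=a(z,v(z))-s\,\theta(z)\,,\qquad G(z)=b(z,v(z))-\log K(z)\,.\]
At $z=z_0$, the $(1,0)$-differentials of $a$ and $b$ with respect to $(\lambda,\mu)$ at the origin are
\[\frac{\nu_0\,d\lambda+d\mu}{2i\nu_0}\qquad\text{and}\qquad\frac{d\lambda+\bar\nu_0\,d\mu}2-\frac{\nu_0\,d\lambda+d\mu}{2\Re\nu_0}\,.\]
On $S_2$ we have $|\nu_0|\leq\sqrt2/K<1/\sqrt2$, so these forms are linearly independent. There is thus a unique choice of the linear parts of $\lambda,\mu$ for which $dF=dG=0$ at $z_0$. We then choose the quadratic parts so that all derivatives $F_{jl},G_{jl}$ vanish at $z_0$. On $S_1$ there is a second recipe: take $\mu=0$, and choose $\lambda$ so that $dF$ and all $F_{jl}$ vanish at $z_0$. We use it at the points of $S_1\setminus S_2$.

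In either recipe the linear parts depend continuously on $(z_0,v_0)$ in $S_2$, respectively in $S_1$. This will give the bound on $v'(z_0)$. The linear parts also determine $H_F$ and $H_G$ at $z_0$. By Taylor's formula, it is enough to arrange that
\begin{equation}\label{eq:negative}
sH_F<0\ \text{ when }|s|=1\text{ (in both recipes)}\,,\qquad H_G<0\ \text{ on }S_2\,.
\end{equation}
Indeed, each of the inequalities describing $C(z)$ that is an equality at $(z_0,v_0)$ then holds along $v$ near $z_0$, and the strict ones persist by continuity.

\emph{Null directions.} Let $z_0\in\partial\Omega$, let $Z$ be a unit null vector at $z_0$, and let $g=\nu(z,v(z))$. We regard $a$ as the function $\Im\log(-g)$ of $z$. By Lemma~\ref{lem:null}, $Z\overline Za=0$. Hence $sH_F(Z,Z)=-\frac14$ when $|s|=1$.

On $S_2$, write $G=\log|v|-\log|g|-\log\cos a-\log K$. The component of $Zv$ orthogonal to $v_0$ has length at most $|Z\mu|$, so
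\begin{equation}\label{eq:HG}
H_G(Z,Z)\leq\frac{|Z\mu|^2}2-\beta+\frac{|Za|^2}{\cos^2a}-t\,.
\end{equation}
In the following estimates the implied constants depend only on $\Omega$. From $ZF=0$ we get $|Za|\leq\frac14$. Since $2iZa=Zg/g-\alpha$, both $Zg/g$ and $\overline Zg/g$ are $O(1)$. Hence so is $Z\log(-\Re g)$, because $|g|\leq\sqrt2\,|\Re g|$. The relations $ZG=0$ and $Zg=O(1)$ now read
\[Z\lambda+\bar\nu_0Z\mu=O(t)\,,\qquad\nu_0Z\lambda+Z\mu=O(1)\,.\]
As $|\nu_0|\leq\sqrt2/t$, eliminating $Z\lambda$ gives $Z\mu=O(1)$. By~\eqref{eq:HG}, $H_G(Z,Z)\leq O(1)-t$. We fix $t$ so that this is negative.

\emph{The remaining directions.} Over $\partial\Omega$, the sets $S_1,S_2$ are compact and do not depend on $M,M'$. If $Z$ is complex tangent at $z_0\in\partial\Omega$, then $Z\lambda$ and $Z\mu$ do not depend on $M,M'$ either. On such vectors, each form in~\eqref{eq:negative} therefore equals $P(Z)-MH_\rho(Z,Z)$. Here $P$ is continuous, independent of $M,M'$, and negative on the unit vectors with $H_\rho(Z,Z)=0$. By pseudoconvexity and compactness, we can fix $M$ so that the forms are negative on all unit complex tangent vectors.

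For $z_0\in\partial\Omega$, the linear parts of $\lambda,\mu$ do not depend on $M'$. So on arbitrary vectors each form equals $P'(Z)-\frac{M'}2|\nu(z_0,Z)|^2$, with $P'$ independent of $M'$. For large $M'$, compactness gives~\eqref{eq:negative} over $\partial\Omega$. By continuity, \eqref{eq:negative} also holds for $|\rho(z_0)|<r_0$ if $r_0$ is small.
\end{proof}

From now on the cones are those of Proposition~\ref{prop:cones}, and $C_r(z)=\{v\in C(z):|v|\leq r\}$. We fix first $\kappa\in(0,\frac12)$ and then $r\in(0,r_0)$ so small that $C_1r<1$, that normal coordinates are valid on $\{|\rho|<2r\}$, and that the following hold for $|\rho(z)|<r$:
\begin{itemize}
\item[(I)] the two inequalities defining $C(z)$ are strict on $B(-\bn(z),\kappa)$;
\item[(II)] $\rho(z+v)\leq\rho(z)-\kappa|v|$ for all $v\in C_r(z)$;
\item[(III)] $|\bn(z+v)-\bn(z)|<\kappa$ for $|v|\leq r$.
\end{itemize}
Condition (II) can be met because $d\rho_z(v)\leq-|v|/K(z)$ on $C(z)$. Finally, we set $\sigma=\kappa r/4$.

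\section{Study of the pseudoconvex hulls}\label{sec:hulls}

\begin{definition}
A point $z_0\notin U$ is a \emph{concave point} of an open set $U$ if $U$ contains $\{q<0\}$ near $z_0$ for some smooth real function $q$ such that $q(z_0)=0$, $dq(z_0)\neq0$, and the Levi form of $q$ at $z_0$ is negative on some complex tangent vector of $\{q=0\}$.
\end{definition}

This notion is invariant under local biholomorphisms. A concave point of $U$ is also a concave point of every larger open set that omits it. We use two classical facts.
\begin{itemize}
\item[(F1)] An open subset of $\bbC^n$ is pseudoconvex if and only if it has no concave point \cite[Theorem 4.1.25]{H2}.
\item[(F2)] (Levi's extension theorem.) A concave point of $U$ has a neighborhood $Q$ such that every $f\in\cO(U)$ agrees on $Q\cap\{q<0\}$ with an element of $\cO(Q)$.
\end{itemize}

\begin{definition}
An open set $U$ with $\Ob\subset U\subseteq\Omega_\sigma$ is \emph{admissible} if it has no concave point in $\Omega_\sigma$. For $0<\varepsilon<\sigma$, we let $U_\varepsilon$ be the interior of the intersection of all admissible sets containing $\Omega_\varepsilon$.
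\end{definition}

\begin{remark}\label{rmk:minimal}
By (F1), admissibility means that $U\cap B$ is pseudoconvex for every ball $B\Subset\Omega_\sigma$. The interior of an intersection of pseudoconvex open sets is pseudoconvex. Therefore $U_\varepsilon$ is the smallest admissible set containing $\Omega_\varepsilon$, and it decreases as $\varepsilon$ decreases. If $V$ is a pseudoconvex neighborhood of $\Ob$, then $V\cap\Omega_\sigma$ is admissible. Hence $V\supseteq U_\varepsilon$ for small $\varepsilon$.
\end{remark}

For an open set $E\supseteq\Omega_\varepsilon$, define
\[E^\flat=\Omega\cup\big\{z:\ |\rho(z)|<\sigma\,,\ z+C_r(z)\subset E\big\}\,.\]
This set is open, since the graph of $z\mapsto C_r(z)$ is closed and bounded. It is contained in $E\cap\Omega_\sigma$, and it contains $\Omega_\varepsilon$ by (II).

\begin{lemma}\label{lem:flat}
If $E^\flat$ is not admissible, then $E$ has a concave point $z_1\in\Omega_\sigma$ such that $z_1-y\bn(z_1)\in E$ for all small $y>0$.
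\end{lemma}

\begin{proof}
Let $z_0\in\Omega_\sigma$ be a concave point of $E^\flat$. Then $\rho(z_0)>0$, and there is $v_0\in C_r(z_0)$ with $z_1:=z_0+v_0\notin E$. By (II), $0<\rho(z_1)<\sigma-\kappa|v_0|$. So $z_1\in\Omega_\sigma$ and $|v_0|<r/4$.

Take $v$ as in Proposition~\ref{prop:cones}. The map $z\mapsto z+v(z)$ is biholomorphic near $z_0$, because $C_1r<1$. It sends $z_0$ to $z_1$, and the nearby points of $E^\flat$ into $E$. Hence $z_1$ is a concave point of $E$.

By (I) and (III), the vector $-\bn(z_1)$ satisfies the inequalities defining $C(z_0)$ strictly. Their left-hand sides are subadditive and positively homogeneous in $v$. So $w=v_0-y\bn(z_1)$ also satisfies them strictly, and $|w|<r$ for small $y>0$. By continuity, $z_0+w-z\in C_r(z)$ for all $z$ near $z_0$. Choosing such a $z$ in $E^\flat$, we get $z_1-y\bn(z_1)=z_0+w\in E$.
\end{proof}

\begin{proposition}\label{prop:saturated}
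If $z\in U_\varepsilon$ and $|\rho(z)|<\sigma$, then $z+C_r(z)\subset U_\varepsilon$. In particular, $U_\varepsilon$ is connected and, for such $z$,
\begin{equation}\label{eq:cone}
B(z-y\bn(z),\kappa y)\subset U_\varepsilon\qquad\text{for }0<y<r/2\,.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:flat}, $U_\varepsilon^\flat$ is admissible. Since $\Omega_\varepsilon\subseteq U_\varepsilon^\flat\subseteq U_\varepsilon$, minimality gives $U_\varepsilon^\flat=U_\varepsilon$. This proves the first assertion for $z\notin\Omega$. For $z\in\Omega$ it follows from (II). The remaining assertions follow from (I).
\end{proof}

\begin{proposition}\label{prop:extension}
Every $f\in\cO(\Omega_\varepsilon)$ extends to a single-valued holomorphic function on $U_\varepsilon$.
\end{proposition}

\begin{proof}
By a \emph{subgraph} we mean a set
\[\Omega\cup\{x+y\bn(x):x\in\partial\Omega,\ 0\leq y<h(x)\}\,,\]
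where $h:\partial\Omega\to(0,\sigma]$ is lower semicontinuous. Subgraphs are open and connected. Unions and finite intersections of subgraphs are subgraphs. By the identity theorem, there is therefore a largest subgraph $E\supseteq\Omega_\varepsilon$ to which all elements of $\cO(\Omega_\varepsilon)$ extend. Let $h$ be its height function.

It suffices to show that $E^\flat$ is admissible, for then $U_\varepsilon\subseteq E^\flat\subseteq E$. If it is not, Lemma~\ref{lem:flat} provides a concave point of $E$ of the form $z_1=x+h(x)\bn(x)$, with $h(x)<\sigma$. Take a small $d>0$ and a small connected neighborhood $X$ of $x$ in $\partial\Omega$ on which $h>h(x)-d/2$. We may assume that the box
\[Q=\{x'+y\bn(x'):x'\in X,\ |y-h(x)|<d\}\]
lies in $\Omega_\sigma\setminus\Ob$ and has the property in (F2). The set $Q\cap E$ is connected, because each of its points can be moved along the normal into the layer $y<h(x)-d/2$. So the extension of $f\in\cO(E)$ to $Q$ agrees with $f$ on all of $Q\cap E$. Thus all elements of $\cO(\Omega_\varepsilon)$ extend to the subgraph $E\cup Q$, contradicting the maximality of $E$.
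\end{proof}

We denote the extension by $f$ as well. It obeys the following weighted maximum principle.

\begin{proposition}\label{prop:weighted}
Let $f\in\cO(\Omega_\varepsilon)$, $k\geq1$ and $c>\sup_\Omega(2\delta/\kappa)^k|f|$. There is $\varepsilon'\in(0,\varepsilon]$ such that
\[|v|^k|f(z+v)|<c\qquad\text{for all }z\in U_{\varepsilon'}\setminus\Omega\text{ and all }v\in C_r(z)\,.\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:saturated}, the set
\[W=\Omega\cup\big\{z\in U_\varepsilon:\ |\rho(z)|<\sigma\,,\ |v|^k|f(z+v)|<c\text{ for all }v\in C_r(z)\big\}\]
is well defined and open. If $z\in\partial\Omega$ and $0\neq v\in C_r(z)$, then $\kappa|v|\leq\delta(z+v)$ by (II). Hence $W\supset\Ob$, and so $W\supseteq\Omega_{\varepsilon'}$ for some $\varepsilon'$. It remains to show that $W$ is admissible.

Suppose $z_0\in\Omega_\sigma$ is a concave point of $W$. It belongs to $U_\varepsilon$, for otherwise it would be a concave point of $U_\varepsilon$. Thus $|v_0|^k|f(z_0+v_0)|\geq c$ for some $v_0\in C_r(z_0)$. If $|v_0|\geq r/2$, then (II) gives $\delta(z_0+v_0)\geq\kappa|v_0|-\sigma\geq\kappa|v_0|/2$, against the choice of $c$. So $|v_0|<r/2$.

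With $v$ as in Proposition~\ref{prop:cones}, the function $u(z)=|v(z)|^k|f(z+v(z))|$ is continuous and plurisubharmonic on a small ball $B$ around $z_0$. We have $u<c$ on $W\cap B$ and $u(z_0)\geq c$. Then $z_0$ is a concave point of the pseudoconvex set $\{z\in B:u(z)<c\}$, which contradicts (F1).
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Exactly one of the following alternatives holds.
\begin{enumerate}[(A)]
\item The sets $U_\varepsilon$ form a neighborhood basis of $\Ob$. For small $\varepsilon$, the set $U_\varepsilon$ is pseudoconvex and is the envelope of holomorphy of $\Omega_\varepsilon$.
\item There are a domain $N\supset\Omega$ and a nonempty open set $D\subset N\setminus\Ob$ with the following properties. Every pseudoconvex neighborhood of $\Ob$ contains $N$, every $f\in\cO(\Ob)$ extends holomorphically from $\Omega$ to $N$, and there is a constant $C$ such that
\begin{equation}\label{eq:bound}
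\sup_D|f|\leq C^k\sup_\Omega\delta^k|f|\qquad\text{for all }f\in\cO(\Ob)\text{ and }k\geq1\,.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
The alternatives exclude each other. Suppose that for every $\tau>0$ some $U_\varepsilon$ is contained in $\Omega_\tau$. If $U_\varepsilon\subseteq\Omega_{\sigma/2}$, then $U_\varepsilon$ has no concave point at all, so it is pseudoconvex. Together with Proposition~\ref{prop:extension}, this gives (A).

Otherwise there is $\tau\in(0,\sigma)$ such that no $U_\varepsilon$ is contained in $\Omega_\tau$. Being connected, each $U_\varepsilon$ contains a point $z_\varepsilon$ with $\rho(z_\varepsilon)=\tau$. Let $z_*$ be a limit point of the $z_\varepsilon$ as $\varepsilon\to0$. By~\eqref{eq:cone} and the monotonicity of $U_\varepsilon$, the domain
\[N=\Omega\cup\bigcup_{0<y<r/2}B(z_*-y\bn(z_*),\kappa y)\]
lies in every $U_\varepsilon$. The first two assertions of (B) follow from Remark~\ref{rmk:minimal} and Proposition~\ref{prop:extension}.

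Let $B_0\subset N\setminus\Ob$ be a small ball centered at $z_*-\frac\tau2\bn(z_*)$, and put $D=\{z-\frac\tau4\bn(z):z\in B_0\}$. If $B_0$ is small enough, $D$ is an open subset of $N\setminus\Ob$. Apply Proposition~\ref{prop:weighted} with $z\in B_0$ and $v=-\frac\tau4\bn(z)$. This gives~\eqref{eq:bound} with $C=8/(\kappa\tau)$.
\end{proof}

\section{Study of holomorphic approximation}\label{sec:approximation}

Alternative (A) gives no lower bound for the distance between $\partial\Omega$ and $\partial U_\varepsilon$ in terms of the largest value of $\rho$ on $U_\varepsilon$. The uniform cone condition~\eqref{eq:cone} turns out to be an adequate substitute.

\begin{theorem}\label{thm:approximation}
Under alternative {\rm(A)}, $\cO(\Ob)$ is dense in $A^\infty(\Omega)$ for the $C^\infty$ topology.
\end{theorem}

The proof is given in the next section. We also need two known consequences of Kohn's regularity theorem~\cite{Ko}, valid on every smoothly bounded pseudoconvex domain.
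\begin{itemize}
\item[(F3)] $A^\infty(\Omega)$ is dense in $A^2(\Omega)$, see~\cite{Ca}.
\item[(F4)] For every $p\notin\Ob$ there are $g_1,\ldots,g_n\in A^\infty(\Omega)$ with $\sum_j(z_j-p_j)g_j=1$, see~\cite{HS}.
\end{itemize}
We write $K_U$ for the Bergman kernel of a domain $U$.

\begin{theorem}\label{thm:main}
For a bounded pseudoconvex domain $\Omega\subset\bbC^n$ with $C^\infty$ boundary, the following are equivalent:
\begin{enumerate}[(i)]
\item $\Ob$ has a Stein neighborhood basis;
\item $\Omega$ has trivial Nebenh\"ulle;
\item $\cO(\Ob)$ is dense in $A^\infty(\Omega)$ for the $C^\infty$ topology;
\item $\cO(\Ob)$ is dense in $A^2(\Omega)$;
\item for some $k\geq1$, $\cO(\Ob)$ is dense in $A^\infty(\Omega)$ for the norm $\sup_\Omega\delta^k|f|$;
\item $\Ob$ is holomorphically convex, that is, every character of $\cO(\Ob)$ is evaluation at a point of $\Ob$;
\item $K_{\Omega_\varepsilon}(w,w)\to K_\Omega(w,w)$ as $\varepsilon\to0^+$, for every $w\in\Omega$.
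\end{enumerate}
They all hold under alternative {\rm(A)} and all fail under alternative {\rm(B)}.
\end{theorem}

\begin{proof}
We first compare (iv) and (vii). As $\varepsilon$ decreases to $0$, the numbers
\[K_{\Omega_\varepsilon}(w,w)=\sup_{0\neq f\in A^2(\Omega_\varepsilon)}\frac{|f(w)|^2}{\|f\|^2_{L^2(\Omega_\varepsilon)}}\qquad\text{increase to}\qquad\sup_{0\neq f\in\cO(\Ob)}\frac{|f(w)|^2}{\|f\|^2_{L^2(\Omega)}}\,.\]
The limit is the value at $(w,w)$ of the reproducing kernel of the closure of $\cO(\Ob)$ in $A^2(\Omega)$. It equals $K_\Omega(w,w)$ for all $w$ exactly when the orthogonal complement of this closure is zero. Thus (iv) and (vii) are equivalent.

Next, (iii) implies (iv) by (F3). Also (iv) implies (v), since $\sup_\Omega\delta^n|f|\leq C\|f\|_{L^2(\Omega)}$ by the mean value inequality.

Assume (A). Then (i) holds, and hence so does (ii). Property (iii) is Theorem~\ref{thm:approximation}, and (iv), (v), (vii) follow. Let $\chi$ be a character of $\cO(\Ob)$ and $p=(\chi(z_1),\ldots,\chi(z_n))$. For every Stein neighborhood $V$ of $\Ob$, the characters of $\cO(V)$ are point evaluations. So $p\in V$ and $\chi(f)=f(p)$ for $f\in\cO(V)$. This gives (vi).

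Assume (B). Then (i) and (ii) fail, because every pseudoconvex neighborhood of $\Ob$ contains $N$. Fix $p\in D$. The map $f\mapsto f(p)$ is a character of $\cO(\Ob)$, so (vi) fails. Suppose (v) holds. Approximate the functions $g_j$ of (F4) by $f_j\in\cO(\Ob)$, and set $f=1-\sum_j(z_j-p_j)f_j$. Then $\sup_\Omega\delta^k|f|$ is as small as we please, whereas $f(p)=1$. This contradicts~\eqref{eq:bound}. So (v) fails, and with it (iii), (iv) and (vii).
\end{proof}

\begin{corollary}\label{cor:necessary}
Suppose that $\Ob$ has no Stein neighborhood basis. Then some element of $A^\infty(\Omega)$ is not in the closure of $\cO(\Ob)$ in $L^1(\Omega)$. In particular, $\cO(\Ob)$ is dense neither in $\cO(\Omega)\cap C(\Ob)$ nor in any of the spaces $A^q(\Omega)$, $1\leq q<\infty$. Moreover, its closure in $A^2(\Omega)$ has infinite codimension.
\end{corollary}

\begin{proof}
The first statement follows from the failure of (v), since $\sup_\Omega\delta^{2n}|f|\leq C\|f\|_{L^1(\Omega)}$.

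Let $Y$ be the closure of $\cO(\Ob)$ in $A^2(\Omega)$. It is invariant under multiplication by polynomials. If $A^2(\Omega)/Y$ were finite dimensional, some nonzero polynomial $P$ would satisfy $PA^2(\Omega)\subseteq Y$. Choose $p\in D$ with $P(p)\neq0$. By~\eqref{eq:bound}, evaluation at $p$ extends to a continuous functional on $Y$ that vanishes on each $(z_j-p_j)Y$. Applying it to $P=\sum_j(z_j-p_j)Pg_j$, we get $P(p)=0$, a contradiction.
\end{proof}

\begin{remark}
Let $\cW\subset\bbC^3$ be one of the smoothly bounded pseudoconvex worm domains of~\cite{KPS}. Over the region $|\log|z_2|^2|<\mu$, $|\log|z_3|^2|<\mu$, it is given by $|z_1-e^{i\log|z_2z_3|^2}|<1$. Suppose $\mu>\frac\pi4$, and fix $\gamma$ with $\frac\pi4<\gamma<\min\{\mu,\frac\pi2\}$. The annuli
\[\{(-x,w,w):\ |\log|w|^2|\leq\gamma\}\,,\qquad0\leq x\leq-2\cos2\gamma\,,\]
have their boundaries in $\overline\cW$, and the one with $x=0$ lies in $\overline\cW$. By the continuity principle, every Stein neighborhood of $\overline\cW$ contains the points $(-x,1,1)$, which are not in $\overline\cW$ for $x>0$. So Corollary~\ref{cor:necessary} applies. This strengthens the non-density theorem of~\cite{KPS}, which is proved there for $\mu>4\pi$.
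\end{remark}

\section{Proof of Theorem~\ref{thm:approximation}}\label{sec:proof}

Assume alternative (A). We consider only those $\varepsilon$ for which $U_\varepsilon\subseteq\Omega_{\sigma/2}$, so that $U_\varepsilon$ is pseudoconvex. We need Sobolev estimates for $\db$ on $U_\varepsilon$ that are uniform in $\varepsilon$. They come from combining Kohn's large weights~\cite{Ko} with a reproducing formula of Calder\'on type supported in a cone. We write $W^s(U)$ for the space of functions or forms whose derivatives up to order $s$ lie in $L^2(U)$.

\begin{lemma}\label{lem:sobolev}
For each integer $s\geq1$ there is a constant $C_s$, independent of $\varepsilon$, with the following property. For every $\db$-closed $(0,1)$-form $g\in W^s(U_\varepsilon)$ there is $u$ with $\db u=g$ and $\|u\|_{W^s(U_\varepsilon)}\leq C_s\|g\|_{W^s(U_\varepsilon)}$.
\end{lemma}

\begin{proof}
Write $U=U_\varepsilon$. By~\eqref{eq:cone}, there are a finite open cover $\{V_i\}$ of $\{\rho\leq\sigma/2\}$, balls $B_i\subset B(0,2)$ and $y_0>0$, all independent of $\varepsilon$, such that
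\begin{equation}\label{eq:translate}
(U\cap V_i)-yB_i\subset U\qquad\text{for }0<y<y_0\,.
\end{equation}
Near a point $p$ with $|\rho(p)|\leq\sigma/2$ one can take $B_i=B(\bn(p),\kappa/2)$, and on $\{\rho<-\sigma/2\}$ any ball will do. Fix a smooth partition of unity $\{\chi_i\}$ on $\{\rho\leq\sigma/2\}$ subordinate to this cover.

Let $T>\max\{1,1/y_0\}$ and $h=1/T$. Let $\|\cdot\|_T$ be the norm of $L^2(U,e^{-T|z|^2})$, and set
\[\tn g=\sum_{|\beta|\leq s}h^{|\beta|}\|D^\beta g\|_T\,.\]
The constants $C$ below do not depend on $T$ or $\varepsilon$.

\emph{A reproducing formula.} Fix $i$. Choose $\varphi\in C_0^\infty(B_i)$ with integral $1$ and vanishing moments of orders $1,\ldots,s-1$. In real coordinates $x$, all moments of $\operatorname{div}(x\varphi)$ of order less than $s$ vanish. Hence $\operatorname{div}(x\varphi)=\sum_{|\gamma|=s}D^\gamma\psi^\gamma$ with $\psi^\gamma\in C_0^\infty(B_i)$. Put $\varphi_y(x)=y^{-2n}\varphi(x/y)$, and similarly for other functions. Integrating the identity $\partial_y\varphi_y=-y^{-1}(\operatorname{div}(x\varphi))_y$ over $0<y<h$, we write the Dirac mass at the origin as
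\begin{equation}\label{eq:reproducing}
\varphi_h+\sum_{|\gamma|=s}D^\gamma b^\gamma\,,\qquad b^\gamma:=\int_0^hy^{s-1}\psi^\gamma_y\,dy\,.
\end{equation}
For $0\leq j\leq s$, the Fourier transforms satisfy
\[(h|\xi|)^j|\widehat{\varphi_h}(\xi)|\leq C\,,\qquad(h|\xi|)^j|\widehat{b^\gamma}(\xi)|\leq h^j\int_0^hy^{s-j}(y|\xi|)^j|\widehat{\psi^\gamma}(y\xi)|\,\frac{dy}y\leq Ch^s\,.\]
Plancherel's theorem turns these into bounds for convolution operators on $L^2(\bbC^n)$. The kernels are supported in $B(0,2h)$. On a fixed bounded set, the weight $e^{-T|z|^2}$ varies by a bounded factor over distances comparable to $h$. Decomposing into cubes of side $h$, we therefore obtain
\begin{equation}\label{eq:convolution}
\tn{\varphi_h*w}\leq C\|w\|_T\,,\qquad\tn{b^\gamma*w}\leq Ch^s\|w\|_T
\end{equation}
for every $w\in L^2(U)$, extended by zero.

\emph{Local solutions.} The forms $D^\gamma g$ with $|\gamma|\in\{0,s\}$ are $\db$-closed and square integrable. By H\"ormander's estimate \cite[Lemma 4.4.1]{H1}, there are functions $w_\gamma$ with $\db w_\gamma=D^\gamma g$ and $\|w_\gamma\|_T\leq CT^{-1/2}\|D^\gamma g\|_T$. Set
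\[u_i=\varphi_h*w_0+\sum_{|\gamma|=s}b^\gamma*w_\gamma\,.\]
By~\eqref{eq:translate}, near any point of $U\cap V_i$ these convolutions only involve values on a compact subset of $U$. Thus~\eqref{eq:reproducing} gives $\db u_i=g$ on $U\cap V_i$. By~\eqref{eq:convolution}, $\tn{u_i}\leq CT^{-1/2}\tn g$.

\emph{Iteration.} Define $Sg=\sum_i\chi_iu_i$ and $Rg=g-\db Sg=-\sum_iu_i\,\db\chi_i$. The form $Rg$ is $\db$-closed, and
\[\tn{Sg}+\tn{Rg}\leq CT^{-1/2}\tn g\,.\]
Fix $T$ so that $CT^{-1/2}\leq\frac12$. Then $u=\sum_{m\geq0}SR^mg$ solves $\db u=g$, and $\tn u\leq\tn g$. For this $T$, the norm $\tn\cdot$ is equivalent to that of $W^s(U)$, uniformly in $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approximation}]
Extend $f\in A^\infty(\Omega)$ to $\widetilde f\in C_0^\infty(\bbC^n)$, and fix $s\geq1$. The form $g=\db\widetilde f$ is smooth and vanishes on $\Omega$. The volume of $U_\varepsilon\setminus\Omega$ tends to $0$ with $\varepsilon$, so $\|g\|_{W^s(U_\varepsilon)}\to0$. Let $u_\varepsilon$ be the solution given by Lemma~\ref{lem:sobolev}. Then $\widetilde f-u_\varepsilon$ is holomorphic on $U_\varepsilon$ and tends to $f$ in $W^s(\Omega)$. Since $s$ is arbitrary, the Sobolev embedding theorem on $\Omega$ completes the proof.
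\end{proof}

\section{Closing remarks}

The extension phenomenon found on the worm domains is not tied to their symmetries or to their annuli. By Theorems~\ref{thm:dichotomy} and~\ref{thm:main}, it occurs on every smoothly bounded pseudoconvex domain on which approximation in $A^2$ or in $A^\infty$ fails.

For uniform approximation of all functions in $\cO(\Omega)\cap C(\Ob)$, we have proved that a Stein neighborhood basis is necessary, but not that it is sufficient. By Theorem~\ref{thm:main}, the Mergelyan property holds if and only if $\Ob$ has a Stein neighborhood basis and $A^\infty(\Omega)$ is dense in $\cO(\Omega)\cap C(\Ob)$. The second condition does not involve the exterior of $\Omega$, and we have not addressed it here.

\end{document}
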